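\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\dist}{dist}

\title{A note on the Dehn surgery number of a typical three-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hom and Lidman found infinitely many hyperbolic integer homology spheres that cannot be obtained by surgery on a knot, and Daemi, Liu, and Miller Eismeier recently constructed examples that require links with arbitrarily many components. We show that this behavior is typical. For every $g \geq 2$ and every $k$, surgeries on links with at most $k$ components have density zero among the three-manifolds with a genus $g$ Heegaard diagram, ordered by the number of crossings. Moreover, a random Heegaard splitting, mapping torus, or integer homology sphere of length $n$ needs at least on the order of $\sqrt{n}$ components, while for finitely supported symmetric walks $O(n/\log n)$ components suffice.
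\end{abstract}

\maketitle

\section*{}

By the theorem of Lickorish \cite{Lickorish} and Wallace \cite{Wallace}, every closed, connected, oriented three-manifold $M$ has a \emph{Dehn surgery number} $s(M)$, the least number of components of a link in $S^3$ on which some rational surgery yields $M$. Lower bounds for $s$ are scarce, especially for integer homology spheres. The inequality $s \geq 2$ was proved for reducible homology spheres by Gordon and Luecke \cite{GL}, for two irreducible ones by Auckly \cite{Auckly}, for infinitely many Seifert fibered ones by Hom, Karakurt, and Lidman \cite{HKL}, and for infinitely many hyperbolic ones by Hom and Lidman \cite{HL}; see also \cite{NST, CL, Chen}. No homology sphere was known to have $s \geq 3$ until Daemi, Liu, and Miller Eismeier \cite{DLME} showed that $s$ is unbounded, even on hyperbolic homology spheres. These irreducible examples are all specially constructed, and they do not tell us whether a typical three-manifold is surgery on a knot. The work of Dunfield and Thurston \cite{DT} shows that a positive proportion of random Heegaard splittings are not, because their first homology is not cyclic. This says nothing about homology spheres, and in genus $g$ neither the rank of the homology nor the weight of the fundamental group can exceed $g$. In this note, we prove that in every genus $g \geq 2$ almost no three-manifold is surgery on a knot, or on a link with any fixed number of components.

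\begin{Theorem}\label{thm:count}
Fix $g \geq 2$ and $k \geq 1$. Let $\cM_g(N)$ be the finite set of homeomorphism types of closed, orientable three-manifolds that have a genus $g$ Heegaard diagram with at most $N$ crossings. Then
\[
\lim_{N \to \infty} \frac{\#\{M \in \cM_g(N) : s(M) \leq k\}}{\# \cM_g(N)} = 0.
\]
The same is true if only hyperbolic manifolds are counted.
\end{Theorem}

The condition on $g$ is needed, as genus one manifolds are surgeries on the unknot. Using random walks, we can also treat homology spheres and estimate how fast $s$ grows. Let $\Sigma$ be a closed, connected, oriented surface of genus $g \geq 2$, with mapping class group $\Mod_g$ and Torelli group $\cI_g$. Given an embedding $\Sigma \subset M$ and $\varphi \in \Mod_g$, form $M_\varphi$ by cutting $M$ along $\Sigma$ and gluing each point $x$ on the positive side to $\varphi(x)$ on the negative side. Call a probability measure $\mu$ on $\Mod_g$ \emph{full} if the semigroup generated by its support is a group, and this group contains a normal subgroup of $\cI_g$ with amenable quotient. For instance, the group may be $\Mod_g$, a finite index subgroup, $\cI_g$, or any term of the Johnson filtration.

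\begin{Theorem}\label{thm:walk}
Let $\Sigma \subset M$ be as above, and let $w_n$ be the product of $n$ independent samples from a probability measure $\mu$ on $\Mod_g$.
\begin{enumerate}
\item If $\mu$ is full, there is a constant $C = C(\mu)$ such that for all $n, k \geq 1$,
\[
\mathbb{P}\big( s(M_{w_n}) \leq k \big) \leq \frac{Ck}{\sqrt{n}}.
\]
\item If $\mu$ is symmetric and finitely supported, there is a constant $C = C(\mu)$ such that, almost surely, $s(M_{w_n}) \leq Cn/\log n$ for all large $n$.
\end{enumerate}
\end{Theorem}

When $\Sigma$ is a Heegaard surface, the $M_{w_n}$ are the random Heegaard splittings of \cite{DT}, and when $M = \Sigma \times S^1$ they are random mapping tori. When $\Sigma$ is a Heegaard surface of $S^3$ and the support of $\mu$ generates $\cI_g$, they are random integer homology spheres; for finitely supported full $\mu$, these are hyperbolic with probability tending to one \cite{Maher}.

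Both theorems come from an unbounded quasimorphism on $\Mod_g$ that bounds the surgery number from below. It plays the role that the signature quasimorphisms of Gambaudo and Ghys \cite{GG} play for the four-genus of closed braids. (For other quasimorphisms adapted to Heegaard splittings, see \cite{MW}. For a comparison of Floer invariants with word length in $\cI_g$, see \cite{AKL}.) Our only input from gauge theory is the following theorem about Fr{\o}yshov's invariant $q_3$. From now on, manifolds are smooth, compact, connected, and oriented, and $P$ is the Poincar\'e sphere, oriented as $-1$-surgery on the left-handed trefoil.

\begin{proposition}[{\cite[Theorem 2]{DLME}}]\label{prop:q3}
There is an integer-valued invariant $q_3$ of integer homology spheres such that $q_3(Y \# P) = q_3(Y) + 1$ and
\[
-b^+(W) \leq q_3(Y') - q_3(Y) \leq b^-(W)
\]
for every cobordism $W$ from $Y$ to $Y'$ with no $2$-torsion in $H_1(W;\Z)$.
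\end{proposition}

It is not known whether $q_3$ is additive, so we replace it with an additive invariant defined on all closed three-manifolds. The method is to stabilize and then dualize, as one does with Livingston's stable four-genus \cite{Livingston}. Let $\dist(M,M')$ be the least number of components of a link in $M$ with a rational surgery to $M'$. This is a metric, it satisfies $\dist(M \# Z, M' \# Z') \leq \dist(M,M') + \dist(Z,Z')$, and $s(M) = \dist(S^3,M)$.

\begin{proposition}\label{prop:lambda}
There is a real-valued invariant $\lambda$ of closed three-manifolds with the following properties.
\begin{enumerate}
\item $\lambda(M \# M') = \lambda(M) + \lambda(M')$, $\lambda(-M) = -\lambda(M)$, and $\lambda(P) = 1$.
\item $|\lambda(M) - \lambda(M')| \leq \dist(M,M')$. In particular, $|\lambda(M)| \leq s(M)$.
\item If $W$ is a cobordism from $Y$ to $Y'$, both integer homology spheres, and $H_1(W;\Z/2) = 0$, then $-b^+(W) \leq \lambda(Y') - \lambda(Y) \leq b^-(W)$.
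\end{enumerate}
\end{proposition}

\begin{proof}
We use the Hahn--Banach theorem in this form. If $p$ is a nonnegative subadditive function on an abelian group $A$, then a real-valued homomorphism defined on a subgroup and bounded above by $p$ extends to $A$ with the same bound. (Apply the usual proof to the sublinear function $\lim_n p(nx)/n$ on $A \otimes \Q$.) Write $nY$ for the connected sum of $n$ copies of $Y$.

For an integer homology sphere $Y$, let $p(Y)$ be the minimum of $b^-(X)$ over all four-manifolds with $\partial X = Y$ and $H_1(X;\Z/2) = 0$. This is a nonnegative subadditive function on the homology cobordism group. Proposition~\ref{prop:q3} gives $p(nP) \geq n$ for $n \geq 0$, so there is a homomorphism $\lambda_0 \leq p$ on this group with $\lambda_0(P) = 1$. If $W$ is as in (3), then deleting a neighborhood of an arc from $Y$ to $Y'$ leaves a manifold with boundary $Y' \# -Y$ and with the same first homology and intersection form. Hence $\lambda_0(Y') - \lambda_0(Y) \leq b^-(W)$. Reversing orientations gives the other inequality, so $\lambda_0$ satisfies (3).

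Next we check that $\lambda_0$ satisfies (2), following the proof of \cite[Corollary 1]{DLME}. Suppose that the homology sphere $Y'$ is surgery on a $k$-component link in the homology sphere $Y$. Expanding the coefficients as continued fractions turns this into an integral surgery, in which each component acquires a chain of unknots with framings at least $2$. The resulting two-handle cobordism $W$ has $H_1(W;\Z) = 0$, and the chains span a positive definite subspace of $H_2(W;\Q)$ of codimension $k$. Thus $\lambda_0(Y') - \lambda_0(Y) \leq b^-(W) \leq k$, and the same holds with $Y$ and $Y'$ exchanged.

Now let $A$ be the Grothendieck group of all closed three-manifolds under connected sum, and put
\[
\|x\| = \min\{\dist(M,M') : x = [M] - [M']\}.
\]
This function is subadditive and symmetric. Suppose that $[Y] - [Y'] = [M] - [M']$, where $Y$ and $Y'$ are homology spheres. Then $Y \# M' \# Z_0 \cong Y' \# M \# Z_0$ for some $Z_0$, so $Z = M' \# Z_0$ satisfies $\dist(Y \# Z, Y' \# Z) \leq \dist(M,M')$. Replacing one copy of $Y$ at a time gives $\dist(nY \# Z, nY' \# Z) \leq n \dist(M,M')$, and therefore
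\[
n |\lambda_0(Y) - \lambda_0(Y')| \leq \dist(nY, nY') \leq n \dist(M,M') + 2s(Z).
\]
Letting $n \to \infty$, we see that $\lambda_0$ defines a homomorphism, bounded by $\|\cdot\|$, on the subgroup of $A$ generated by homology spheres. Extend it to a homomorphism $\lambda_1 \leq \|\cdot\|$ on $A$, and set $\lambda(M) = \frac{1}{2}(\lambda_1(M) - \lambda_1(-M))$. Then $\lambda$ satisfies (1) and (2). It agrees with $\lambda_0$ on homology spheres, so it also satisfies (3).
\end{proof}

A \emph{cut system} on $\Sigma$ is an isotopy class of $g$ disjoint curves with connected complement. The group $\Mod_g$ acts transitively on the set $\cC$ of cut systems. For $\alpha, \beta \in \cC$, let $M(\alpha,\beta)$ be the manifold built from $\Sigma \times [0,1]$ by attaching two-handles along $\alpha \times \{0\}$ and $\beta \times \{1\}$ and capping off with two balls. Exchanging $\alpha$ and $\beta$ reverses its orientation, as does applying an orientation-reversing homeomorphism to both. We fix one cut system $\alpha$ for the rest of the note, and write $Y_\varphi = M(\alpha, \varphi\alpha)$. The first part of the next proposition is a standard fact about Heegaard triples.

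\begin{proposition}\label{prop:cut}
\leavevmode
\begin{enumerate}
\item Surgery on $\beta \times \{\frac12\} \subset M(\alpha,\gamma)$ with the surface framing yields the connected sum $M(\alpha,\beta) \# M(\beta,\gamma)$.
\item For any $\Sigma \subset M$ and any $\varphi_1, \dots, \varphi_r \in \Mod_g$,
\[
\dist\big(M_{\varphi_1 \cdots \varphi_r},\ M \# Y_{\varphi_1} \# \cdots \# Y_{\varphi_r}\big) \leq (r+2)g.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
When we do surgery on a curve in a surface with the surface framing, the new solid torus is a union of two three-dimensional two-handles, one attached to each side of the surface. Doing this along a cut system compresses the surface to a sphere. In (1), the two sides of this sphere are punctured copies of $M(\alpha,\beta)$ and $M(\beta,\gamma)$.

For (2), take a collar on the negative side of the gluing surface in $M_{\varphi_1 \cdots \varphi_r}$. Place the cut systems
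\[
\alpha,\quad \varphi_1\alpha,\quad \varphi_1\varphi_2\alpha,\quad \dots,\quad \varphi_1 \cdots \varphi_r \alpha
\]
on successive levels of the collar, with the last one nearest the gluing surface, and do surgery on all $(r+1)g$ curves with the surface framing. The levels become spheres. The $j$th region between consecutive spheres is a twice-punctured copy of $M(\varphi_1 \cdots \varphi_{j-1}\alpha, \varphi_1 \cdots \varphi_j \alpha) \cong Y_{\varphi_j}$. What lies outside these regions is $M$ cut along $\Sigma$, with two-handles attached along $\alpha$ on both sides. The surgered manifold is therefore $M^* \# Y_{\varphi_1} \# \cdots \# Y_{\varphi_r}$, where $M^*$ is obtained from $M$ by surgery on the $g$ curves of $\alpha$.
\end{proof}

Define
\[
h(\beta) = \lambda(M(\alpha,\beta)) \qquad \text{and} \qquad f(\varphi) = h(\varphi\alpha) = \lambda(Y_\varphi).
\]
Since $M(\varphi\alpha, \varphi\beta) \cong M(\alpha,\beta)$, Proposition~\ref{prop:lambda} and Proposition~\ref{prop:cut}(1), applied to the triple $(\alpha, \varphi\alpha, \varphi\beta)$, give
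\begin{equation}\label{eq:h}
|h(\varphi\beta) - f(\varphi) - h(\beta)| \leq g.
\end{equation}
Taking $\beta = \psi\alpha$ shows that $f$ is a quasimorphism:
\begin{equation}\label{eq:quasi}
|f(\varphi\psi) - f(\varphi) - f(\psi)| \leq g.
\end{equation}
Let $\sigma$ be an orientation-reversing involution of $\Sigma$ that preserves $\alpha$. Since $\lambda$ changes sign with the orientation, we also have
\begin{equation}\label{eq:odd}
f(\varphi^{-1}) = f(\sigma\varphi\sigma) = -f(\varphi).
\end{equation}

\begin{proposition}\label{prop:unbounded}
The function $f$ is unbounded on every normal subgroup of $\cI_g$ with amenable quotient.
\end{proposition}

\begin{proof}
Suppose that $Y = M(\alpha,\beta)$ is an integer homology sphere. Since $P$ has Heegaard genus two, there is a cut system $\gamma$ with $M(\beta,\gamma) \cong P$. Let $J_1, \dots, J_g \subset Y \# P$ be the cores of the surgery in Proposition~\ref{prop:cut}(1). Perform $-1$-surgery on $J_1$, then on $J_2$, and so on, each time with respect to the Seifert framing in the homology sphere produced by the previous step. Every step is a negative definite two-handle cobordism between homology spheres. By Proposition~\ref{prop:lambda}, the final homology sphere $Y'$ satisfies
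\[
\lambda(Y') \geq \lambda(Y \# P) = \lambda(Y) + 1.
\]
On the other hand, the meridian of $J_i$ is the surface-framed longitude of the curve $\beta_i$ of $\beta$. Thus an integral slope for $J_i$ is a slope $1/n_i$ for $\beta_i$ with respect to the surface framing, where $n_i \in \Z$. Such a surgery changes the gluing along $\Sigma \times \{\frac12\}$ by a power of the Dehn twist about $\beta_i$ \cite{Lickorish}. Hence $Y' = M(\alpha,\beta')$ for some cut system $\beta'$. Starting from a cut system $\beta^0$ with $M(\alpha,\beta^0) \cong S^3$ and iterating, we find homology spheres $M(\alpha,\beta)$ with $h(\beta)$ arbitrarily large.

Each homology sphere $M(\alpha,\beta)$ is of the form $M(\alpha,\varphi\beta^0)$ with $\varphi \in \cI_g$. We recall the argument. The mapping classes that extend over a given handlebody realize all symplectic automorphisms of $H_1(\Sigma;\Z)$ that preserve the span of its meridians \cite{Birman}. The spans of $\beta$ and $\beta^0$ are both Lagrangian complements to the span of $\alpha$, so some $\theta$ extending over the $\alpha$-handlebody carries the first to the second. Write $\beta = \psi\beta^0$. Then $\theta\psi$ preserves the span of $\beta^0$, so $\varphi = \theta\psi\theta'$ lies in $\cI_g$ for some $\theta'$ extending over the $\beta^0$-handlebody. This $\varphi$ is as required. By \eqref{eq:h}, $f$ is unbounded on $\cI_g$.

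The homogenization $\bar f(\varphi) = \lim_j f(\varphi^j)/j$ is a homogeneous quasimorphism with $|\bar f - f| \leq g$ \cite[Chapter 2]{Calegari}, so it is nonzero on $\cI_g$. Suppose that $f$ is bounded on a normal subgroup $G$ of $\cI_g$ with amenable quotient. For $\varphi \in \cI_g$ and $x \in G$ we have $(\varphi x)^j \in \varphi^j G$, and hence $\bar f(\varphi x) = \bar f(\varphi)$. Thus $\bar f$ descends to $\cI_g/G$. A homogeneous quasimorphism on an amenable group is a homomorphism \cite[Chapter 2]{Calegari}, so $\bar f$ is a homomorphism on $\cI_g$. If $\varphi$ is a separating twist or a bounding pair map, then $\dist(Y_{\varphi^j}, Y_1) \leq 2$ for all $j$, so $\bar f(\varphi) = 0$. These elements generate $\cI_g$ \cite{Powell}, and we have a contradiction.
\end{proof}

To count manifolds, we regard cut systems as points in the space $\ML$ of measured laminations on $\Sigma$. Let $m$ be the Thurston measure on $\ML$. It is preserved by $\Mod_g$ and $\sigma$, and is homogeneous of degree $6g-6$, so it determines a measure class on the space $\PML$ of rays. Let $i$ denote geometric intersection number, and let $\ell$ denote length in a fixed hyperbolic metric. Both are continuous and homogeneous, and the sets $\{\ell \leq R\}$ are compact. In particular, $i(\xi,\zeta) \leq C_0 \ell(\xi)\ell(\zeta)$ for some constant $C_0$. An essential curve bounding a disk in the handlebody determined by $\beta \in \cC$ is a \emph{$\beta$-meridian}. Let $\Lambda \subset \{\ell = 1\}$ be the closure of the set of laminations $a/\ell(a)$, where $a$ ranges over the $\alpha$-meridians. We need the following known facts.

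\begin{proposition}\label{prop:ML}
\leavevmode
\begin{enumerate}
\item \textup{(Mirzakhani \cite{Mirzakhani})} As $N \to \infty$, the measures $N^{6-6g} \sum_{\beta \in \cC} \delta_{\beta/N}$ converge vaguely to $\kappa m$, for some constant $\kappa > 0$.
\item \textup{(Masur \cite{Masur82, Masur85})} The actions of $\Mod_g$ on $\ML$ and on $\PML \times \PML$ are ergodic.
\item \textup{(Masur \cite{Masur82}, Veech \cite{Veech})} Almost every $\xi \in \ML$ is filling and uniquely ergodic, so that $i(\xi,\zeta) = 0$ only when $\zeta$ is a multiple of $\xi$.
\item \textup{(Kerckhoff \cite{Kerckhoff}; see also Gadre's appendix to \cite{LM})} The image of $\Lambda$ in $\PML$ has measure zero.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:escape}
For every compact set $K \subset \ML$ and every $k$,
\[
\#\{\beta \in \cC : \beta/N \in K,\ |h(\beta)| \leq k\} = o(N^{6g-6}).
\]
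\end{proposition}

\begin{proof}
We show that otherwise $f$ would be bounded. Consider the measures
\[
\nu_N = N^{6-6g} \sum_{\beta \in \cC} \delta_{(\beta/N,\, h(\beta))}
\]
on $\ML \times \R$. They are uniformly bounded on compact sets by Proposition~\ref{prop:ML}(1). If the conclusion fails, then a subsequence converges vaguely to a measure $\nu$ with $\nu(K \times [-k,k]) > 0$. Proposition~\ref{prop:ML}(1) also gives $\nu(E \times \R) \leq \kappa m(E)$ for all Borel sets $E$.

Put $D = g+1$. For a closed interval $I \subset \R$ and $\varphi \in \Mod_g$, let $I^\varphi$ be the closed $D$-neighborhood of $I + f(\varphi)$. We claim that
\begin{equation}\label{eq:transport}
\nu(E \times I) \leq \nu(\varphi E \times I^\varphi).
\end{equation}
If $I$ is bounded, choose continuous functions $v, v' \colon \R \to [0,1]$ such that $v = 1$ on $I$, the support of $v'$ lies in $I^\varphi$, and $v(t) \leq v'(t')$ whenever $|t' - f(\varphi) - t| \leq g$. Since $\varphi$ permutes $\cC$, inequality \eqref{eq:h} gives
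\[
\int u(\xi) v(t) \, d\nu_N \leq \int u(\varphi^{-1}\xi) v'(t) \, d\nu_N
\]
for every continuous, compactly supported $u \geq 0$. Passing to the limit proves \eqref{eq:transport}. The case of unbounded $I$ follows by monotone convergence.

Taking $I = \R$ shows that the projection of $\nu$ to $\ML$ is $\Mod_g$-invariant. It is nonzero and absolutely continuous, so by ergodicity it equals $\rho m$ for a constant $\rho > 0$. Disintegrate $\nu$ into probability measures $\nu_\xi$ on $\R$, so that $\nu(E \times I) = \rho \int_E \nu_\xi(I) \, dm(\xi)$. For each $I$ and $\varphi$, \eqref{eq:transport} says that $\nu_\xi(I) \leq \nu_{\varphi\xi}(I^\varphi)$ almost everywhere. Hence the median
\[
F_0(\xi) = \inf\{t \in \Q : \nu_\xi((-\infty,t]) \geq \tfrac12\}
\]
satisfies $F_0(\varphi\xi) \leq F_0(\xi) + f(\varphi) + D$ almost everywhere. Applying this also to $\varphi^{-1}$ and using \eqref{eq:odd}, we get $|F_0(\varphi\xi) - F_0(\xi) - f(\varphi)| \leq D$. Set $F(\xi) = \frac12(F_0(\xi) - F_0(\sigma\xi))$. By \eqref{eq:odd} again, for all $\varphi$ and almost all $\xi$,
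\begin{equation}\label{eq:F}
|F(\varphi\xi) - F(\xi) - f(\varphi)| \leq D \qquad \text{and} \qquad F(\sigma\xi) = -F(\xi).
\end{equation}

We now use the following observation twice. If a measurable function $u$ on an ergodic $\Mod_g$-space satisfies $|u \circ \varphi - u| \leq 2D$ almost everywhere for all $\varphi$, then almost all of its values lie in one interval of length $2D$. Indeed, $\sup_\varphi u \circ \varphi$ is invariant, and hence constant almost everywhere.

First take $u(\xi) = F(t\xi) - F(\xi)$ on $\ML$, for a fixed $t > 0$. The observation applies by \eqref{eq:F}. Since $u \circ \sigma = -u$, it follows that $|u| \leq D$ almost everywhere. This holds for every $t$, so Fubini's theorem shows that $F$ is essentially bounded on almost every ray $x \in \PML$. Let $\widehat F(x)$ be its essential supremum on $x$. By \eqref{eq:F},
\[
|\widehat F(\varphi x) - \widehat F(x) - f(\varphi)| \leq D
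\]
for all $\varphi$ and almost all $x$. Next take $u(x,y) = \widehat F(x) - \widehat F(y)$ on $\PML \times \PML$. The observation shows that $u$ is essentially bounded, and hence so is $\widehat F$. The last inequality then implies that $f$ is bounded on $\Mod_g$, contradicting Proposition~\ref{prop:unbounded}.
\end{proof}

A single manifold has many Heegaard diagrams, so Theorem~\ref{thm:count} also requires a lower bound on the number of distinct manifolds. Let $\cD_N$ be the set of $\Mod_g$-orbits of ordered pairs of cut systems with intersection number at most $N$. We call its elements \emph{diagrams}. Every member of $\cM_g(N)$ comes from one.

\begin{proposition}\label{prop:census}
There are constants $R, c > 0$ such that:
\begin{enumerate}
\item for $N \geq 1$, every diagram in $\cD_N$ has a representative $(\alpha,\beta)$ with $\ell(\beta) \leq RN$;
\item for large $N$, the set $\cM_g(N)$ contains at least $cN^{6g-6}$ hyperbolic manifolds.
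\end{enumerate}
\end{proposition}

\begin{proof}
For (1), choose a representative $(\alpha,\beta)$ in minimal position, and let $\Sigma'$ be the complement of annuli around $\alpha$. Then $\beta \cap \Sigma'$ consists of at most $N$ essential arcs and at most $g$ closed curves. Up to isotopy and orientation-preserving homeomorphisms of $\Sigma'$ that preserve each boundary component, there are only finitely many systems of disjoint, non-parallel, homotopically nontrivial arcs and curves. So after applying a mapping class that fixes $\alpha$, we may assume that each component of $\beta \cap \Sigma'$ has length bounded by a constant. In each annulus $\beta$ consists of disjoint spanning arcs, and after a power of the twist about the core these all have bounded length as well. This proves (1). Put $K = \{\ell \leq R\}$.

For (2), define a continuous function on $\ML$ by
\[
\Phi(\xi) = \min \Big( i(\zeta_0,\zeta_1) + \cdots + i(\zeta_{2g-1},\zeta_{2g}) + i(\zeta_{2g},\xi) \Big),
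\]
where the minimum is over the compact set of \emph{chains} $(\zeta_0, \dots, \zeta_{2g})$ of unit length laminations with $\zeta_0 \in \Lambda$. Since $i(\zeta,\zeta) = 0$, shorter chains can be padded by repetition without changing the sum. If $\xi$ is as in Proposition~\ref{prop:ML}(3) and $\Phi(\xi) = 0$, then every term of a minimizing chain is a multiple of $\xi$, so $\xi/\ell(\xi) \in \Lambda$. Therefore $\Phi > 0$ almost everywhere, by Proposition~\ref{prop:ML}(4).

We first bound $\#\cD_N$ from below. Choose $\eta_0 > 0$ so that the open set $U = \{\ell < R,\ \Phi > \eta_0\}$ has positive measure. Suppose that $\varphi\alpha = \alpha$ and that $\xi$ and $\varphi\xi$ both lie in $U$. Let $a$ be a component of $\alpha$. For any $\zeta$ of unit length, the chain $(a/\ell(a), \zeta)$ gives
\[
\eta_0 < \frac{i(\alpha,\zeta)}{\ell(a)} + i(\zeta,\xi) = \frac{i(\alpha,\varphi\zeta)}{\ell(a)} + i(\varphi\zeta,\varphi\xi) \leq C_0 \Big( \frac{\ell(\alpha)}{\ell(a)} + R \Big) \ell(\varphi\zeta).
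\]
Thus $\varphi^{-1}$ increases lengths by at most a fixed factor, and only finitely many mapping classes do so. Consequently, the map from $\{\beta \in \cC : \beta/N \in U\}$ to diagrams has fibers of bounded size. Its image lies in $\cD_{N'}$, where $N' = C_0 \ell(\alpha) R N$. By Proposition~\ref{prop:ML}(1), there is $c_1 > 0$ with $\#\cD_N \geq c_1 N^{6g-6}$ for all large $N$.

Now choose $\eta > 0$ so small that $\kappa m(K \cap \{\Phi \leq \eta\}) < c_1/4$. Call a diagram in $\cD_N$ \emph{good} if both it and the diagram with its two cut systems exchanged have representatives of the form $(\alpha,\beta)$ with $\Phi(\beta/N) > \eta$. A diagram with no such representative has one with $\beta/N$ in the compact set $K \cap \{\Phi \leq \eta\}$, by (1). So by Proposition~\ref{prop:ML}(1), there are at least $\frac12 c_1 N^{6g-6}$ good diagrams when $N$ is large. It remains to show that the manifold of a good diagram is hyperbolic and arises from a bounded number of elements of $\cD_N$.

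Let $(\alpha,\beta)$ represent a good diagram, with $\Phi(\beta/N) > \eta$. There is $\psi \in \Mod_g$ with $\psi\beta = \alpha$ and $\Phi(\psi\alpha/N) > \eta$. Put $C_1 = C_0\ell(\alpha)$, and let $b$ be any $\beta$-meridian. Then $\psi b$ is an $\alpha$-meridian, and the constant chain at $\psi b/\ell(\psi b)$ gives
\begin{equation}\label{eq:long}
\eta N \ell(\psi b) \leq i(\psi b, \psi\alpha) = i(b,\alpha) \leq C_1 \ell(b).
\end{equation}
We also have $i(b,\beta) = i(\psi b,\alpha) \leq C_1 \ell(\psi b)$. Hence, for large $N$,
\[
i\Big(\frac{b}{\ell(b)}, \frac{\beta}{N}\Big) \leq \frac{C_1^2}{\eta N^2} < \frac{\eta}{2}.
\]
Since $\Phi(\beta/N) > \eta$, every chain with $\zeta_{2g} = b/\ell(b)$ must satisfy
\begin{equation}\label{eq:chain}
i(\zeta_0,\zeta_1) + \cdots + i(\zeta_{2g-1},\zeta_{2g}) > \eta/2.
\end{equation}
In particular, no path of length at most $2g$ in the curve graph joins an $\alpha$-meridian to a $\beta$-meridian. That is, the splitting has Hempel distance greater than $2g$. It follows that $M(\alpha,\beta)$ is hyperbolic, by \cite{Hempel} and geometrization, and that its genus $g$ Heegaard surface is unique up to isotopy, by \cite{ST}.

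Up to exchanging the cut systems and reversing the orientation of $\Sigma$, any diagram in $\cD_N$ for this manifold is therefore represented by a pair $(\alpha',\beta')$ in which $\alpha'$ consists of $\alpha$-meridians and $\beta'$ of $\beta$-meridians. For components $a$ of $\alpha'$ and $b$ of $\beta'$, inequalities \eqref{eq:chain} and \eqref{eq:long} give
\[
i(a,b) \geq \frac{\eta}{2}\, \ell(a) \ell(b) \geq \frac{\eta^2 N}{2C_1}\, \ell(a) \ell(\psi b).
\]
Summing over $a$ and $b$ and using $i(\alpha',\beta') \leq N$, we obtain $\ell(\alpha')\ell(\psi\beta') \leq 2C_1/\eta^2$. Each factor is at least the length of the shortest geodesic, so each is bounded above independently of $N$ and $\beta$. This leaves a bounded number of choices for $\alpha'$ and $\psi\beta'$, and completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Proposition~\ref{prop:census}(1), every member of $\cM_g(N)$ is homeomorphic to some $M(\alpha,\beta)$ with $\ell(\beta/N) \leq R$. If its surgery number is at most $k$, then $|h(\beta)| \leq k$ by Proposition~\ref{prop:lambda}(2). By Proposition~\ref{prop:escape}, there are $o(N^{6g-6})$ such manifolds. Both assertions now follow from Proposition~\ref{prop:census}(2).
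\end{proof}

For the lower bound in Theorem~\ref{thm:walk}, we adapt Erd\H{o}s's solution of the Littlewood--Offord problem \cite{Erdos}. Unlike the central limit theorem for quasimorphisms \cite{BH}, this needs no moment condition. The upper bound uses a cancellation of blocks of logarithmic length, an idea that appears in work on stable commutator length \cite{CM} and on the four-genus of two-bridge knots \cite{BKLMR, CLMR}.

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
We begin with (1). By Proposition~\ref{prop:unbounded}, the group generated by the support of $\mu$ contains an element $z$ with $\bar f(z) > 0$. Write $z$ and $z^{-1}$ as products of $p_1$ and $p_2$ elements of the support. For every $j \geq 1$, both the identity and $\tau = z^{(p_1+p_2)j}$ are products of exactly $p = p_1(p_1+p_2)j$ elements of the support. Choose $j$ so that $f(\tau) \geq 3g+1$. By \eqref{eq:quasi},
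\begin{equation}\label{eq:flip}
f(x \tau y) \geq f(xy) + 1 \qquad \text{for all } x, y \in \Mod_g.
\end{equation}
The law of a product of $p$ steps can be written as
\[
\mu^{*p} = \varepsilon \cdot \tfrac12(\delta_1 + \delta_\tau) + (1-\varepsilon)\mu'
\]
for some $0 < \varepsilon < 1$ and some probability measure $\mu'$.

Divide the $n$ steps into $B = \lfloor n/p \rfloor$ blocks of length $p$ and a remainder. Independently for each block, we may declare it \emph{free} with probability $\varepsilon$, and then sample its product uniformly from $\{1,\tau\}$ if it is free and from $\mu'$ if it is not. Condition on the set of free blocks, on the products of the other blocks, and on the remainder. If there are $T$ free blocks, then
\[
w_n = x_0 \tau^{e_1} x_1 \cdots \tau^{e_T} x_T,
\]
where the $x_i$ are fixed and $e$ is uniform in $\{0,1\}^T$. By \eqref{eq:flip}, for each $t \in \R$ the set of $e$ with $f(w_n) \in [t,t+1)$ is an antichain. By Sperner's theorem, its probability is at most $2^{-T}\binom{T}{\lfloor T/2 \rfloor} \leq (T+1)^{-1/2}$. Since $T$ is binomial with parameters $B$ and $\varepsilon$, the mean of $(T+1)^{-1}$ is at most $1/(\varepsilon(B+1)) \leq p/(\varepsilon n)$. The Cauchy--Schwarz inequality now gives
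\[
\mathbb{P}\big( f(w_n) \in [t,t+1) \big) \leq \sqrt{p/(\varepsilon n)}.
\]
By Proposition~\ref{prop:lambda} and Proposition~\ref{prop:cut}(2), $|\lambda(M_{w_n}) - \lambda(M) - f(w_n)| \leq 3g$. Hence
\begin{equation}\label{eq:small}
\mathbb{P}\big( |\lambda(M_{w_n})| \leq k \big) \leq (2k + 6g + 1)\sqrt{p/(\varepsilon n)}.
\end{equation}
As $|\lambda| \leq s$, this proves (1).

For (2), let $S \geq 2$ bound the size of the support of $\mu$, take $n$ large, and put $L = \lfloor \frac14 \log_S n \rfloor$. Divide the steps into $r = \lfloor n/L \rfloor$ blocks of length $L$ and a remainder. Each block is one of at most $n^{1/4}$ words. For such a word $u$, let $X_u$ be the number of blocks equal to $u$, and let $\bar u$ be the formal inverse of $u$. Since $\mu$ is symmetric, $X_u - X_{\bar u}$ is a sum of at most $n$ independent variables with mean zero and values in $[-1,1]$. By Hoeffding's inequality, outside an event of probability at most $2n^{1/4}\exp(-n^{1/3}/2)$ we have $|X_u - X_{\bar u}| \leq n^{2/3}$ for every $u$. By the Borel--Cantelli lemma, this almost surely holds for all large $n$.

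When it holds, all but at most $n^{11/12}$ of the blocks can be matched in pairs $u, \bar u$. (If $u = \bar u$, match copies of $u$ with each other.) Rearrange the blocks so that matched blocks are adjacent, and let $w'$ be the resulting product. Connected sum is commutative, so applying Proposition~\ref{prop:cut}(2) to both orderings of the $r+1$ factors gives
\[
\dist(M_{w_n}, M_{w'}) \leq 2(r+3)g.
\]
The matched blocks cancel, so $w'$ is a product of at most $L(n^{11/12}+1)$ elements of the support. Each of these is a product of boundedly many Dehn twists, and each twist is realized by one surgery \cite{Lickorish}. Therefore
\[
s(M_{w_n}) \leq s(M) + 2(r+3)g + O(n^{11/12}\log n),
\]
which is at most $Cn/\log n$ for large $n$.
\end{proof}

\begin{remark}
Let $M = S^3$, and let $\mu$ be full and supported in $\cI_g$, so that $Y = M_{w_n}$ is an integer homology sphere. Then \eqref{eq:small} has two further consequences. By Proposition~\ref{prop:lambda}(3), with probability at least $1 - Ck/\sqrt{n}$, the manifold $Y$ bounds no smooth four-manifold $X$ with $H_1(X;\Z/2) = 0$ and $b_2(X) \leq k$. By additivity of $\lambda$, with probability at least $1 - C/\sqrt{n}$ we have $s(jY) \geq j$ for all $j$ at once. Auckly asked whether every connected sum of $j$ nontrivial homology spheres has surgery number at least $j$ \cite[Problem 3.102(A)]{Kirby}. Our argument confirms this for the multiples of a typical homology sphere, but does not settle the general question.
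\end{remark}

\begin{remark}
Symmetry cannot be dropped from Theorem~\ref{thm:walk}(2). If a finitely supported measure gives $f$ a mean greater than $g$, for example by putting most of its mass on $\tau$, then \eqref{eq:quasi} and the law of large numbers show that $s(M_{w_n})$ almost surely grows linearly. For symmetric walks, we do not know where the true order of growth lies between $\sqrt{n}$ and $n/\log n$. The same gap occurs in the estimates of \cite{CLMR} for the four-genus of a random two-bridge knot.
\end{remark}

\end{document}
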